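\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Py}{\mathbb P}
\newcommand{\La}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathbf N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Averaging of reaction--diffusion equations on a simplex]{Averaging of stochastic reaction--diffusion equations on a simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the large noise limit of a random field on the circle with values in a simplex. The subdominant part of its generator contains the heat flow. The dominant part consists of a reaction and a multiplicative space-time white noise, both vanishing on the vertices. For any number of vertices and for general noise coefficients, the field converges to a Feller process of vertex-valued configurations. Its domain walls are Brownian motions with constant drifts, and new domains are created at the rates of the Markov chain found by Faure in finite dimension. The drifts are averages of the reaction over a stationary random front. We prove that this front exists, is unique and attracts all fronts, which was known for the Wright--Fisher noise. No duality is used. A counterexample shows that our nondegeneracy hypothesis cannot be dropped.
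\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider Markov processes with generators
\begin{equation}\label{gen}
\La_\gamma=\La^{(0)}+\gamma\La^{(1)},\qquad \gamma\to+\infty .
\end{equation}
The averaging principle predicts that $e^{t\La_\gamma}$ converges to $\mathcal Pe^{t\mathcal P\La^{(0)}\mathcal P}\mathcal P$, where $\mathcal P$ is the ergodic projector of $\La^{(1)}$ (see \cite{Ku}). Motivated by quantum trajectories \cite{BBCCNP}, Faure \cite{F} proved this for diffusions in a simplex $K$, when $\La^{(1)}$ is a pure noise which vanishes exactly on the vertices. The limit is a Markov chain on the vertices. Faure and Rousset \cite{FR} then gave an abstract theorem, which requires that the dominant process converge to an effective state space and that $\La^{(0)}\mathcal P$ map enough test functions to bounded functions.

We ask what becomes of this picture when a copy of the simplex sits at each point of a one-dimensional space, the copies are coupled by diffusion, and the dominant generator has a drift. This leads to the system
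\begin{equation}\label{spde}
\partial_tu=\underbrace{\tfrac12\partial_x^2u+b(u)+\sigma_0(u)\dot B}_{\La^{(0)}}+\underbrace{\gamma f(u)+\sqrt\gamma\,\sigma(u)\dot W}_{\gamma\La^{(1)}},\qquad u_t(x)\in K,
\end{equation}
driven by independent space-time white noises. It describes several competing types under strong selection and strong fluctuations. Its generator has the form \eqref{gen}, but the scheme above breaks down. The dominant part pushes $u$ towards vertex-valued functions, on which the Laplacian is singular, and it does not define a process on its own. Inside layers of width $1/\gamma$ between domains, the heat flow and the noise have the same strength for every $\gamma$.

The known results concern two types and the Wright--Fisher noise $\sqrt{u(1-u)}$. Without reaction, Tribe \cite{Tr} showed that interfaces become annihilating Brownian motions, and Mueller and Tribe \cite{MT} showed that a single interface has a stationary shape. The limit is the continuum voter model of \cite{Ev,DEFKZ,HOV}. With a reaction $f$, Mueller, Mytnik and Ryzhik \cite{MMR} completed a bound of Conlon and Doering \cite{CD}. They proved that, for strong noise, the speed of a single front is given by the average of $\int f(u)\,dx$ over that stationary shape. These works rely on the duality of the Wright--Fisher equation with coalescing Brownian motions, and \cite{MMR} also uses a Girsanov transform to remove $f$.

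Other noise coefficients arise from individual-based models \cite{GY}, and the coefficients in \cite{F} are Lipschitz. Already for $\sigma(u)=f(u)=u(1-u)$, the tools above are missing. No such duality is available, a front never takes the values $0$ and $1$ \cite{Mu1}, and $\int(f/\sigma)^2dx$ is infinite on the line. To our knowledge, even the existence of a stationary interface was not known for this noise.

The aim of this article is to solve the averaging problem for \eqref{spde} on the circle, for any number of types and for a class of noises that contains the Wright--Fisher noise and all nondegenerate Lipschitz noises. We prove three results.
\begin{itemize}
\item On each edge of $K$, the equation without reaction has a unique stationary front, which attracts every front (Theorem \ref{t1}).
\item A martingale problem with two parameters, an antisymmetric matrix $c$ of velocities and a Markov generator $Q$, defines a Feller process of vertex-valued configurations (Theorem \ref{t2}).
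\item The solutions of \eqref{spde} converge to this process (Theorem \ref{t3}). Here $Q$ is the generator found in \cite{F}, and $c_{ij}$ is the average of the reaction over the stationary front between the vertices $i$ and $j$.
\end{itemize}
So the constant of \cite{MMR} governs the whole dynamics, for general noise. The limit is of the same kind as the continuum voter model perturbations \cite{NRS} built from the Brownian net \cite{SS}, which have been obtained from models with a branching and coalescing dual (see also \cite{EFS}). We do not use these objects.

The main new step is a classification of the \emph{infinite} stationary measures of the equation without reaction that have a finite density of interfaces. They are all superpositions of translates of single fronts between two vertices. This gives a replacement lemma in the spirit of the one-block estimate of \cite{GPV}, in a regime where the relevant configurations have vanishing density. Several other ideas are borrowed. Fractional moments are a classical way to prove dissipation, see \cite{CCKK}. Coupling through the total mass of a difference is due to Mueller \cite{Mu2}. Second moment identities for interfaces appear in \cite{Tr}, and martingale problems with a separation of types condition in \cite{BHO}. The removal of a drift goes back to Dawson \cite{Da}; we apply it only to the limit.

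Section \ref{s2} contains the definitions and the statements, and Section \ref{s3} the proofs of Theorems \ref{t2} and \ref{t3}. Section \ref{s4} discusses the hypotheses and gives the counterexample. Theorem \ref{t1} is proved in the Appendix.

\section*{Notations}
Fix $q\ge2$. We use barycentric coordinates, so that $K=\{z\in\R_+^q:\sum_iz_i=1\}$ has the set of vertices $K_0=\{e_1,\dots,e_q\}$. For $z,z'\in K$ we put
\[
d(z)=1-\max_iz_i,\qquad \rho(z,z')=1-z\cdot z' .
\]
The number $\rho(z,z')$ is the probability that independent samples of $z$ and $z'$ differ. Hence $\rho$ is affine in each variable and satisfies the triangle inequality. Moreover $\rho(z,z')$ is at least $d(z)$, $z_i-z_i'$ and $\frac12|z-z'|^2$.

Let $\T=\R/\mathbb Z$. The space $\M$ of measurable maps $\T\to K$, modulo null sets, is compact and metrizable for the weak topology. We write $\langle u,\phi\rangle=\int u\cdot\phi\,dx$. The spaces $E=C(\R,K)$ and $\mathcal W=C(\R_+\times\R,K)$ carry the locally uniform topology, and $E^*$ is $E$ deprived of the $q$ constant functions $e_i$. The spatial shift is $\tau_a\eta=\eta(\cdot+a)$, the heat kernel of $\frac12\partial_x^2$ is $p_t$, and $\mu[G]=\int G\,d\mu$. The transpose of $\sigma$ is $\sigma^\dagger$. Constants $C$ and $\kappa>0$ may change from line to line. They never depend on $\gamma$ or on the solution considered.

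\section{Main result}\label{s2}

\subsection{Definitions}
Let $b,f:K\to\R^q$ be Lipschitz. Let $\sigma,\sigma_0:K\to\R^{q\times m}$ be continuous, with rows $\sigma_i,\sigma_{0,i}$, and let $W,B$ be independent $\R^m$-valued white noises. For $i\ne j$ and $\theta\in[0,1]$ put
\[
s_{ij}(\theta)=|\sigma_i(\theta e_i+(1-\theta)e_j)| .
\]
We make three hypotheses.
\begin{itemize}
\item[(H1)] The sums $\sum_ib_i$, $\sum_if_i$, $\sum_i\sigma_i$, $\sum_i\sigma_{0,i}$ vanish, $b_i(z)\ge0$ when $z_i=0$, and
$|f_i(z)|+|\sigma_i(z)|^2+|\sigma_{0,i}(z)|^2\le Cz_i$.
\item[(H2)] The matrix $\sigma$ vanishes only on $K_0$. There are $\kappa>0$ and $\delta_0\in(0,\frac14]$ such that $|\sigma_i(z)|\ge\kappa z_i$ whenever $z_j\ge1-\delta_0$ for some $j\ne i$.
\item[(H3)] For each $s=s_{ij}$, uniqueness in law holds for continuous $[0,1]$-valued solutions of the scalar equation
\begin{equation}\label{edge}
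\partial_tv=\tfrac12\partial_x^2v+s(v)\dot W,\qquad x\in\R .
\end{equation}
\end{itemize}
Hypothesis (H1) keeps the field in $K$ and makes the dominant part tangent to the faces. It implies $|f|+|\sigma|^2+|\sigma_0|^2\le Cd$. Together with (H2) it gives, for $s=s_{ij}$,
\begin{equation}\label{sbounds}
\kappa\,\theta(1-\theta)\le s(\theta)\le C\sqrt{\theta(1-\theta)} .
\end{equation}

\begin{remark}
Hypothesis (H3) holds if $s$ is Lipschitz \cite{Sh2}, if $s$ is H\"older of order larger than $3/4$ \cite{MP}, or if $s$ is a multiple of $\sqrt{\theta(1-\theta)}$ \cite{Sh1}. Two examples satisfying (H1)--(H3) are the Wright--Fisher noise $\sigma_{ik}(z)=\sqrt{z_k}(\delta_{ik}-z_i)$, and the noise $\sigma_i(z)=z_i(h_i-\sum_kz_kh_k)$ of filtering theory, with distinct $h_i\in\R^m$.
\end{remark}

A \emph{solution} of \eqref{spde} on $\T$ is a $K$-valued mild solution on some filtered probability space, continuous for $t>0$, with $u_0\in\M$ possibly random. Solutions are obtained in the usual way, as limit points of finite difference approximations, which stay in $K$ by (H1). We do not need their uniqueness. We use freely the equivalence between the mild form and the martingale problem. We also use the comparison theorem: two solutions of a scalar equation with Lipschitz coefficients, driven by the same noise, stay ordered if they are initially ordered \cite{Mu1,Sh2}.

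We first study \eqref{edge}. A \emph{front} is a continuous $v:\R\to[0,1]$ such that $v-\one_{(-\infty,0)}$ is integrable. Its position is $X(v)=\int(v-\one_{(-\infty,0)})\,dx$, and $\hat v=\tau_{X(v)}v$ is the \emph{centred} front. A solution of \eqref{edge} started from a front is almost surely a front at any given time, since $\E[v_t|v_0]=p_t*v_0$. A law $\pi$ on centred fronts is \emph{stationary} if \eqref{edge} has a solution such that $v_0$ and all the $\hat v_t$ have law $\pi$. Centred fronts are compared with the metric $\mathrm D(v,v')=\inf_a\|v-\tau_av'\|_{L^2}$.

\begin{theorem}[Ergodic Theorem]\label{t1}
Let $s$ be continuous and satisfy \eqref{sbounds}, and assume uniqueness in law for \eqref{edge}. Then there is a unique stationary law $\pi$. It satisfies
\[
\pi\Big[\int_\R s(v)^2dx\Big]=1,\qquad \pi\Big[\int_\R\big(v(1-v)\big)^{3/4}dx\Big]<\infty .
\]
Any two solutions started from fronts can be coupled so that $\|v_t-v'_t\|_{L^2}\to0$ in probability as $t\to\infty$. In particular, from every initial front, $\hat v_t$ converges in law to $\pi$ for the metric $\mathrm D$.
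\end{theorem}

The proof is given in the Appendix. Let $\pi_{ij}$ be the stationary law for $s_{ij}$. For a continuous function $g$ on $K$ with $|g|\le Cd$, define the \emph{front averages}
\begin{equation}\label{avg}
[g]_{ij}=\pi_{ij}\Big[\int_\R g\big(v(x)e_i+(1-v(x))e_j\big)\,dx\Big].
\end{equation}
By uniqueness, the reflection $v\mapsto1-v(-\,\cdot)$ maps $\pi_{ij}$ to $\pi_{ji}$. Hence $[g]_{ij}=[g]_{ji}$.

\begin{definition}
Let $c$ be an antisymmetric $q\times q$ matrix and $Q$ a Markov generator on $\{1,\dots,q\}$. A law on $C(\R_+,\M)$ \emph{solves} $\mathrm{MP}(c,Q)$ if the following two conditions hold.
\begin{itemize}
\item[(i)] Almost surely, $u_t(x)\in K_0$ for almost every $(t,x)$.
\item[(ii)] There are nonnegative random measures $\Lambda_{ij}$, $i<j$, on $\R_+\times\T$, adapted, without atoms in time and of finite mean on bounded sets, with the following property. For every smooth $\phi:\T\to\R^q$,
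\[
M_t(\phi)=\langle u_t,\phi\rangle-\langle u_0,\phi\rangle-\int_0^t\langle u_r,\tfrac12\phi''+Q\phi\rangle\,dr-\sum_{i<j}c_{ij}\int_{[0,t]\times\T}(\phi_i-\phi_j)\,d\Lambda_{ij}
\]
is a continuous martingale with bracket $\sum_{i<j}\int_{[0,t]\times\T}(\phi_i-\phi_j)^2\,d\Lambda_{ij}$.
\end{itemize}
\end{definition}

\subsection{Statements}

\begin{theorem}\label{t2}
For all $c$, $Q$ and $u_0\in\M$, the problem $\mathrm{MP}(c,Q)$ has a unique solution $\overline\Py_{u_0}$ starting from $u_0$. These laws form a Feller process on $\M$.
\end{theorem}

We denote its semigroup by $\overline P_t$.

\begin{theorem}[Averaging]\label{t3}
Assume {\rm(H1)--(H3)} and put, with $c_{ii}=0$,
\begin{equation}\label{cQ}
c_{ij}=[f_i]_{ij},\qquad Q_{ij}=b_j(e_i).
\end{equation}
Let $u^\gamma$ be solutions of \eqref{spde} on $\T$ with deterministic initial conditions $u_0^\gamma\to u_0$ in $\M$. Then $u^\gamma$ converges in law to $\overline\Py_{u_0}$ in $C(\R_+,\M)$, and also in $L^2([0,T]\times\T)$ for every $T$. Moreover, for every $F\in C(\M)$,
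\[
\sup_{t\le T}\ \sup_{u_0\in\M}\big|\E_{u_0}F(u^\gamma_t)-\overline P_tF(u_0)\big|\underset{\gamma\to+\infty}{\longrightarrow}0,
\]
whichever solutions are chosen.
\end{theorem}

The convergence in $L^2$ implies convergence in the Meyer--Zheng topology of $L^2(\T)$-valued paths, which is the analogue of the topology used in \cite{BBCCNP,F}.

\begin{remark}
When $Q=0$ and $u_0$ is a vertex-valued step function, the limit is explicit. The walls move independently, and a wall with $e_i$ on its left and $e_j$ on its right is a Brownian motion with drift $c_{ij}$. Two walls that meet merge into a wall between the two outer types, or disappear if these types coincide. Indeed, by It\^o's formula this system solves $\mathrm{MP}(c,0)$, with $\Lambda_{ij}$ the occupation measure of the walls between $e_i$ and $e_j$. The term $Q$ adds mutations, which create new domains.
\end{remark}

\begin{remark}
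The limit depends on $f$ and $\sigma$ only through their values on the edges of $K$. If $f=0$, it does not depend on $\sigma$ at all. The matrix $Q$ is the generator $(b(e_i)\cdot\nabla H_j)_{i,j}$ of \cite{F}, where $H_j(z)=z_j$ is the absorption probability of the pure noise. It does not involve $f$, although the absorption probabilities of the finite-dimensional dominant diffusion do. So the formula $\mathcal P\La^{(0)}\mathcal P$, applied at each point of space, would give the wrong rates when $f\ne0$.
\end{remark}

\section{Proof of Theorem \ref{t2} and Theorem \ref{t3}}\label{s3}

Here is the plan. We first show that the field is away from the vertices only on a set of measure $O(1/\gamma)$. We then look at it on the scale $1/\gamma$ around a uniformly chosen point, with a weight $\gamma$. In the limit we obtain an infinite stationary measure for the equation without reaction, and we classify such measures. As a result, every local observable can be replaced by its front averages. The limit points then solve $\mathrm{MP}(c,Q)$, for which we prove uniqueness. Subsections \ref{ss1}--\ref{ss3} use neither (H3) nor Theorem \ref{t1}.

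Put $\eps=1/\gamma$ and $\sigma_\gamma=(\sigma,\sqrt\eps\,\sigma_0)$. For a solution $u$ of \eqref{spde}, the field $v_r(x)=u_{\eps^2r}(\eps x)$ solves
\begin{equation}\label{micro}
\partial_rv=\tfrac12\partial_x^2v+\eps f(v)+\eps^2b(v)+\sigma_\gamma(v)\dot W
\end{equation}
on $\T_\gamma=\R/\gamma\mathbb Z$, with a new white noise. We view $v_r$ as a periodic element of $E$. The formal limit of \eqref{micro} is the \emph{neutral equation}
\begin{equation}\label{neutral}
\partial_rw=\tfrac12\partial_x^2w+\sigma(w)\dot W,\qquad x\in\R .
\end{equation}
For $t>0$ define
\[
S(t)=\gamma\,\E\int_0^t\!\!\int_\T|\sigma_\gamma(u)|^2,\qquad D(t)=\gamma\,\E\int_0^t\!\!\int_\T d(u)^{3/4},
\]
and define a translation invariant measure on $E$, which also depends on $t$, by
\[
\nu_\gamma[G]=\eps^2\int_{1\le r\le\gamma^2t}\int_{\T_\gamma}\E\,G(\tau_xv_r)\,dx\,dr .
\]
Its mass is at most $\gamma t$. Writing $\eta$ for the generic element of $E$, we have for bounded $g$
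\begin{equation}\label{scaling}
\gamma\,\E\int_0^t\!\!\int_\T g(u)=\eps^2\,\E\int_0^{\gamma^2t}\!\!\int_{\T_\gamma}g(v)=\nu_\gamma[g(\eta(0))]+O(\eps).
\end{equation}
A solution restarted at a bounded stopping time, and conditioned on an event of its past, is again a solution. So estimates that hold for all solutions also hold conditionally.

\subsection{A priori estimates}\label{ss1}
The first lemma will serve both for \eqref{spde} and for the limit.

\begin{lemma}\label{energy}
Let $u$ be a continuous $\M$-valued process. Let $R$ and $\Theta$ be adapted random measures on $\R_+\times\T$ without atoms in time, $R$ being $\R^q$-valued and $\Theta$ nonnegative. Assume that
\[
M_t(\phi)=\langle u_t,\phi\rangle-\langle u_0,\phi\rangle-\int_0^t\langle u_r,\tfrac12\phi''\rangle\,dr-\int_{[0,t]\times\T}\phi\cdot dR
\]
is a square integrable martingale for smooth $\phi$, and that $\sum_i\langle M(\varphi e_i)\rangle_t=\int_{[0,t]\times\T}\varphi^2d\Theta$ for scalar $\varphi$. Then the masses on $[0,t]\times\T$ satisfy $\E\,\Theta_t\le\sqrt{8\pi t}\,(1+2\,\E|R|_t)$.
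\end{lemma}

\begin{proof}
Apply It\^o's formula for $r\in[0,t]$ to
\[
V_r=\|p_{2t-r}*u_r\|_2^2=\sum_ke^{-4\pi^2k^2(2t-r)}|u_r^{(k)}|^2\in[0,1],
\]
where the $u^{(k)}_r$ are the Fourier coefficients. The terms coming from the Laplacian cancel. The term $R$ contributes $2\int(p_{4t-2r}*u_r)\cdot dR\ge-2|R|_t$. The It\^o correction is $\int_0^t\sum_ke^{-4\pi^2k^2(2t-r)}d\Theta_r$, and this sum is at least $(8\pi t)^{-1/2}$ by the Poisson summation formula. Take expectations.
\end{proof}

For $\eta\in E$, let $H_L(\eta)$ be the H\"older seminorm of order $1/8$ on $[-L,L]$. Put
\[
U_{L,\delta}=\Big\{\eta\in E:\ \sup_{[-L,L]}d(\eta)>\delta\Big\}.
\]
If $\delta\le\frac14$ and $\eta\notin U_{L,\delta}$, then by continuity $\eta$ stays near one and the same vertex on $[-L,L]$.

\begin{lemma}\label{reg}
For all $L,\delta,A>0$,
\[
\nu_\gamma(H_L>C_L+A)\le C_LA^{-4}S(t),\qquad \nu_\gamma(U_{L,\delta})\le C_{L,\delta}\,S(t).
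\]
\end{lemma}

\begin{proof}
For $r\ge1$, the mild form on $[r-1,r]$ writes $v_r$ as the sum of a $C$-Lipschitz function and a stochastic convolution $N_r$. Let $k_a=p_a(\cdot+h)-p_a$, with the heat kernel of $\T_\gamma$. Parseval's formula gives $\int_0^1\|k_a\|_2^2\,da\le|h|$. By Burkholder's inequality and the boundedness of $\sigma_\gamma$,
\[
\E|N_r(x+h)-N_r(x)|^4\le C|h|\;\E\int_{r-1}^r\!\int_{\T_\gamma}k_{r-a}(x-y)^2\,|\sigma_\gamma(v_a(y))|^2\,dy\,da .
\]
Integrating against $\eps^2dx\,dr$ gives at most $Ch^2S(t)$. The Sobolev embedding
\[
H_L(N)^4\le C_L\iint_{[-L,L]^2}|N(y)-N(y')|^4\,|y-y'|^{-5/2}\,dy\,dy'
\]
and Markov's inequality yield the first bound.

If $\eta\in U_{L,\delta}$ and $H_L(\eta)\le C_L+1$, then $d(\eta)\ge\delta/2$ on a subinterval of $[-L,L]$ of fixed length. By (H2), $\int_{-L}^L|\sigma(\eta)|^2$ is then bounded below by a positive constant. Since $\nu_\gamma[\int_{-L}^L|\sigma(\eta)|^2]\le2LS(t)$, the second bound follows.
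\end{proof}

The next lemma says that, near a vertex, the noise removes small amounts of the other types faster than the reaction and the mutations produce them.

\begin{lemma}\label{diss}
For $\gamma$ large enough and $t\le1$, we have $D(t)\le C\,(S(t)+\gamma^{-1/2})$.
\end{lemma}

\begin{proof}
Let $\psi$ be the probability density proportional to $(1-x^2)_+^4$, so that $|\psi''|\le C\sqrt\psi$. For $1\le L<\gamma/2$ let $\psi_L=L^{-1}\psi(\cdot/L)$, and put
\[
m_i=\psi_L*v_i,\qquad \tilde m_i=L^{-1}\one_{[-L,L]}*v_i,\qquad Z=(\psi_L*d(v))^{3/4},
\]
where $v_i$ is the $i$-th coordinate of $v$. Then $m_i\le C\tilde m_i$, and $|m_i''|\le CL^{-2}\sqrt{m_i\tilde m_i}$ by the Cauchy--Schwarz inequality. Let $\chi$ be a smooth nonnegative function equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac34,1]$. Put
\[
\Phi(m)=(m+\eps^2)^{3/4}\chi(m).
\]
Then $|\Phi'(m)|\le C(m+\eps^2)^{-1/4}$ and $\Phi''\le C$. The drift of $\Phi(m_i(x))$ is
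\begin{equation}\label{drift}
\Phi'(m_i)\Big(\tfrac12m_i''+\eps\,\psi_L*f_i(v)+\eps^2\psi_L*b_i(v)\Big)+\tfrac12\Phi''(m_i)\;\psi_L^2*|\sigma_{\gamma,i}(v)|^2 .
\end{equation}
Since $|f_i(v)|\le Cv_i$, the first term is at most
\[
CL^{-2}\tilde m_i^{3/4}+C\eps\,m_i^{3/4}+C\eps^{3/2}.
\]
In particular \eqref{drift} is always at most $C$. Here and below, constants do not depend on $L$.

Call $x$ \emph{good} if $\tau_xv\notin U_{L,\delta_0}$. Then some coordinate $v_j$ is at least $1-\delta_0$ on $[x-L,x+L]$, and \eqref{drift} vanishes for $i=j$. For $i\ne j$ we have $m_i(x)\le\frac14$. Moreover (H2) and the Cauchy--Schwarz inequality give $\psi_L^2*|\sigma_{\gamma,i}|^2\ge\kappa m_i^2/L$ at $x$. Since $(m+\eps^2)^{-5/4}m^2\ge\frac14(m^{3/4}-\eps^{3/2})$, the second term of \eqref{drift} is at most $-\kappa L^{-1}m_i^{3/4}+C\eps^{3/2}$. At a good point we also have
\[
Z(x)\le\sum_{i\ne j}m_i(x)^{3/4}\le qZ(x),\qquad \tilde m_i(x)^{3/4}\le C\big(Z(x-\tfrac L2)+Z(x+\tfrac L2)\big)\quad(i\ne j).
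\]
Using $Z\le1$ at the other points, the drift of $\sum_i\int_{\T_\gamma}\Phi(m_i)\,dx$ is therefore at most
\[
(CL^{-2}+C\eps-\kappa L^{-1})\int_{\T_\gamma}Z\,dx+C\,\mathrm{Leb}\{x\text{ not good}\}+C\gamma\eps^{3/2}.
\]
Fix $L$ large, then take $\gamma$ large, so that the first factor is at most $-\kappa/(2L)$. By Jensen's inequality $\int Z\ge\int d(v)^{3/4}$. The functional $\sum_i\int\Phi(m_i)$ lies in $[0,C\gamma]$. Integrate over $[0,\gamma^2t]$, take expectations and multiply by $\eps^2$. This gives
\[
D(t)\le C\big(\eps+\nu_\gamma(U_{L,\delta_0})+t\sqrt\eps\,\big),
\]
and Lemma \ref{reg} concludes.
\end{proof}

\begin{corollary}\label{apriori}
Let $T>0$. For $\gamma$ large, for all solutions and all $t\le T$,
\begin{equation}\label{SD}
S(t)+D(t)\le C(\sqrt t+\gamma^{-1/2}).
\end{equation}
Moreover, for all $y\in\R$,
\begin{equation}\label{nubounds}
\nu_\gamma[d(\eta(y))^{3/4}]\le C,\qquad \nu_\gamma(U_{|y|,1/4})+\nu_\gamma[\rho(\eta(0),\eta(y))]\le C(1+|y|).
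\end{equation}
\end{corollary}

\begin{proof}
Since $|f|\le Cd$, Lemma \ref{energy} gives $S(t)\le C\sqrt t\,(1+D(t))$ for $t\le1$. With Lemma \ref{diss}, this proves \eqref{SD} for $t$ smaller than a fixed $t_0$. Restarting the solution extends it to $t\le T$. The first bound in \eqref{nubounds} follows. The set $U_{|y|,1/4}$ is covered by $C(1+|y|)$ translates of $U_{1,1/4}$, and outside this set $\rho(\eta(0),\eta(y))\le d(\eta(0))+d(\eta(y))$. So Lemma \ref{reg} gives the second bound.
\end{proof}

\subsection{The field on the microscopic scale}\label{ss2}

\begin{definition}
Let $\N$ be a measure on $\mathcal W$ carried by $\{w_0\in E^*\}$, and let $\nu$ be the image of $\N$ by $w\mapsto w_0$. We call $\N$ \emph{admissible} if:
\begin{itemize}
\item[(a)] $\N(\,\cdot\,|\,w_0\in A)$ is the law of a solution of \eqref{neutral} whenever $0<\nu(A)<\infty$;
\item[(b)] $\N$ is invariant under spatial shifts;
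\item[(c)] $\N[G(w_r)]=\nu[G]$ for all $r\ge0$ and all Borel $G\ge0$ on $E$ that vanish outside $E^*$;
\item[(d)] the function $\Gamma(y)=\nu[\rho(\eta(0),\eta(y))]$ is locally bounded.
\end{itemize}
\end{definition}

By (b) and (d), the sets $\{d(\eta(y))>\delta\}$ have finite measure. Hence $\N$ is $\sigma$-finite.

\begin{proposition}\label{limit}
Let $\gamma\to\infty$ along a sequence, let $u^\gamma$ be solutions, let $t_\gamma\le T$, and let $\varphi\in C(\T,[0,1])$. There are a subsequence and an admissible $\N$, with $\nu[d(\eta(0))^{3/4}]<\infty$, such that for every continuous $g$ with $|g|\le Cd$,
\[
\gamma\,\E\int_0^{t_\gamma}\!\!\int_\T\varphi(x)\,g(u^\gamma_r(x))\,dx\,dr\longrightarrow\nu[g(\eta(0))].
\]
\end{proposition}

\begin{proof}
Define measures on $\mathcal W$ by
\[
\N_\gamma[G]=\eps^2\int_{1\le r\le\gamma^2t_\gamma}\int_{\T_\gamma}\varphi(\eps x)\,\E\,G(\tau_xv_{r+\cdot})\,dx\,dr .
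\]
Their marginals at time $0$ are at most $\nu_\gamma$. Let $\chi_k(\eta)=1\wedge(2k\sup_{[-k,k]}d(\eta)-1)_+$. These functions are continuous and increase to $\one_{E^*}$. They equal $1$ on $U_{k,1/k}$ and $0$ outside $U_{k,1/(2k)}$.

\emph{Construction of $\N$.} By Lemma \ref{reg} and \eqref{SD}, for fixed $k$ the measures $\chi_k(w_0)\N_\gamma$ have bounded masses and tight marginals at time $0$. Each is a multiple of the law of a solution of \eqref{micro}, whose coefficients are bounded. By the mild form and Kolmogorov's criterion, they are tight on $\mathcal W$. Their limit points are multiples of laws of solutions of \eqref{neutral}, because the coefficients converge uniformly and the martingale problem with compactly supported test functions passes to the limit.

Extract a subsequence along which they converge, for every $k$, to measures $\N^k$. For $l\ge2k$ we have $\chi_k\chi_l=\chi_k$, so $\chi_k\N^l=\N^k$. The increasing limit $\N$ of the $\N^k$ therefore satisfies $\chi_k\N=\N^k$ and (a). Furthermore $\N_\gamma[G]\to\N[G]$ for each bounded continuous $G$ that vanishes when $w_0$ is outside some $U_{L,\delta}$. For such a $G$ we have $\N_\gamma[G\circ\tau_a]-\N_\gamma[G]\to0$, by the uniform continuity of $\varphi$ and Lemma \ref{reg}. This gives (b). Property (d) and the bound on $\nu[d^{3/4}]$ follow from \eqref{nubounds} by monotone convergence in $k$. The stated limit follows from the scaling \eqref{scaling} and the inequality
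\[
(1-\chi_k(\eta))\,|g(\eta(0))|\le Ck^{-1/4}d(\eta(0))^{3/4}.
\]

\emph{Proof of {\rm(c)}.} By (b), it suffices to treat a bounded continuous $G\ge0$ that vanishes when $d(\eta(0))\le\delta$, for some $\delta>0$. By the definition of $\N_\gamma$,
\[
|\N_\gamma[G(w_r)]-\N_\gamma[G(w_0)]|\le Cr\eps .
\]
Also $\N_\gamma[G(w_0)]\to\nu[G]$ and $\N_\gamma[\chi_k(w_0)G(w_r)]\to\N[\chi_k(w_0)G(w_r)]$. It remains to show that
\begin{equation}\label{noinflow}
\lim_{k\to\infty}\limsup_{\gamma\to\infty}\N_\gamma\big[G(w_r);\ w_0\notin U_{k,1/k}\big]=0 .
\end{equation}
Let $k\ge4$ and $w_0=\eta\notin U_{k,1/k}$, and let $e_j$ be the vertex nearest to $\eta(0)$. We have $G(w_r)\le C(1-w_{r,j}(0))$ and $|f_j(z)|\le C(1-z_j)$. By the mild form of \eqref{micro} and Gr\"onwall's lemma, the conditional mean of $G(w_r)$ is at most
\[
C_r\Big(\int p_r(y)\,(1-\eta_j(y))\,dy+\eps^2\Big).
\]
Now $1-\eta_j(y)$ is at most $k^{-1/4}d(\eta(y))^{3/4}$ for $|y|\le k$, and at most $d(\eta(y))+\one_{U_{|y|,1/4}}(\eta)$ for $|y|>k$. The mass of $\N_\gamma$ is at most $\gamma T$. So by \eqref{nubounds} the quantity in \eqref{noinflow} is at most
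\[
C_r\Big(k^{-1/4}+\int_{|y|>k}p_r(y)(1+|y|)\,dy+\eps\Big),
\]
which proves the claim.
\end{proof}

\subsection{Classification of admissible measures}\label{ss3}

\begin{lemma}\label{decay}
Let $\zeta$ be a continuous $[0,1]$-valued solution on $\R$ of $\partial_t\zeta=\frac12\partial_x^2\zeta+\alpha\cdot\dot W$, where $\alpha$ is bounded and predictable. If $\zeta_0\in L^1$ almost surely, then $\|\zeta_t\|_2\to0$ in probability as $t\to\infty$.
\end{lemma}

\begin{proof}
By conditioning, assume $\|\zeta_0\|_1\le A$. Then $\E\|\zeta_t\|_1\le A$. The function $\varphi_R(x)=1/\cosh(x/R)$ satisfies $\varphi_R''\le R^{-2}\varphi_R$. Applying It\^o's formula to the nonnegative process $e^{-t/(2R^2)}\langle\zeta_t,\varphi_R\rangle$, we see that the martingale
\[
\int_0^t\!\!\int e^{-r/(2R^2)}\varphi_R\,\alpha\cdot dW
\]
stays above $-A$. It is a time-changed Brownian motion, so its total bracket exceeds $A'$ with probability at most $A/\sqrt{A'}$. Letting $R\to\infty$ gives $\int_0^\infty\|\alpha_r\|_2^2\,dr<\infty$ almost surely.

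Let $\tilde\alpha$ be $\alpha$ set to zero once this integral reaches $A'$. Then $\tilde\alpha=\alpha$ with probability close to $1$ if $A'$ is large, and $h(r)=\E\|\tilde\alpha_r\|_2^2$ is integrable. Let $N'$ and $N''$ be the stochastic convolutions of $\tilde\alpha$ at time $t$, over $[0,t-1]$ and $[t-1,t]$ respectively. Then
\[
\E\|N'\|_2^2=\int_0^{t-1}\frac{h(r)\,dr}{\sqrt{4\pi(t-r)}}\longrightarrow0 .
\]
By the inequalities of Burkholder, Young and H\"older, and the boundedness of $\alpha$,
\[
\E\|N''\|_6^6\le C\,\E\Big(\int_{t-1}^t(t-r)^{-1/2}\big\||\tilde\alpha_r|^2\big\|_3\,dr\Big)^3\le C\int_{t-1}^th(r)\,dr\longrightarrow0 .
\]
Also $\|p_t*\zeta_0\|_2\to0$. On the event $\tilde\alpha=\alpha$,
\[
\|\zeta_t\|_2^2\le\|\zeta_t\|_2\,\|p_t*\zeta_0+N'\|_2+\|\zeta_t\|_{6/5}\,\|N''\|_6 .
\]
The two norms of $\zeta_t$ on the right are bounded in probability, because $0\le\zeta\le1$ and $\E\|\zeta_t\|_1\le A$.
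\end{proof}

\begin{proposition}\label{class}
Let $\N$ be admissible. There are numbers $\lambda_{ij}\in[0,\infty)$, $i\ne j$, and, when $\lambda_{ij}>0$, stationary laws $\pi'_{ij}$ for $s_{ij}$ with $\pi'_{ij}[\int s_{ij}(v)^2dx]=1$, such that for all Borel $G\ge0$,
\[
\nu[G]=\sum_{i\ne j}\lambda_{ij}\int_\R\pi'_{ij}\big[G\big(\tau_a(ve_i+(1-v)e_j)\big)\big]\,da .
\]
\end{proposition}

\begin{proof}
\emph{Step 1. For any admissible measure, if $\Gamma(n)/n\to\lambda$ along the integers, then}
\begin{equation}\label{slope}
\nu[|\sigma(\eta(0))|^2]=2\lambda .
\end{equation}
By the mild form and It\^o's isometry, a solution of \eqref{neutral} started from $\eta$ satisfies
\[
\E\,\rho(w_r(0),w_r(0))+\int_0^r\!\!\int p_{r-a}(y)^2\,\E|\sigma(w_a(y))|^2\,dy\,da=\iint p_r(y)p_r(y')\,\rho(\eta(y),\eta(y'))\,dy\,dy' .
\]
Integrate this identity using (a), (b) and (c):
\[
\Gamma(0)+\sqrt{r/\pi}\;\nu[|\sigma(\eta(0))|^2]=\int p_{2r}(y)\,\Gamma(y)\,dy .
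\]
The function $\Gamma$ is even, subadditive and locally bounded, so $\Gamma(y)=\lambda|y|+o(|y|)$. As $r\to\infty$, the right side is $2\lambda\sqrt{r/\pi}+o(\sqrt r)$. This proves \eqref{slope}.

\emph{Step 2. The part carried by fronts.} For $i\ne j$, let $E_{ij}$ be the set of $\eta\in E$ such that
\[
\int_{-\infty}^0(1-\eta_i)+\int_0^\infty(1-\eta_j)<\infty .
\]
For such an $\eta$, the coordinate $\eta_i$ is a front. Put $X(\eta)=X(\eta_i)$ and $\hat\eta=\tau_{X(\eta)}\eta$, and note that $X(\tau_a\eta)=X(\eta)-a$. Let $\N_{ij}$ be the restriction of $\N$ to $\{w_0\in E_{ij}\}$. Let $\Pi$ be the image by $w\mapsto\tau_{X(w_0)}w$ of the restriction of $\N_{ij}$ to $\{X(w_0)\in[0,1]\}$. By (b) and Tonelli's theorem,
\begin{equation}\label{palm}
\N_{ij}[G]=\int_\R\Pi[G\circ\tau_a]\,da .
\end{equation}
For $\eta\in E_{ij}$ we have $\int\rho(\eta(x),\eta(x+1))\,dx\ge\int(\eta_i(x)-\eta_i(x+1))\,dx=1$. So the mass $\lambda_{ij}$ of $\Pi$ is at most $\Gamma(1)$. Assume $\lambda_{ij}>0$. By (a), $\Pi/\lambda_{ij}$ is the law of a solution of \eqref{neutral}. Under it $w_r\in E_{ij}$ almost surely, since $\E[w_r|w_0]=p_r*w_0$.

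Let $A$ be a Borel set and $G(\eta)=\one\{\eta\in E_{ij},\ X(\eta)\in[0,1],\ \hat\eta\in A\}$. By \eqref{palm} and (c),
\[
\Pi(\hat w_r\in A)=\N_{ij}[G(w_r)]\le\N[G(w_r)]=\nu[G]=\Pi(w_0\in A).
\]
Both sides are measures in $A$ with the same finite mass, so they are equal. Hence $\hat w_r$ has the law of $w_0$ under $\Pi$, and $\N_{ij}$ is itself admissible.

If $k\notin\{i,j\}$, the coordinate $w_{0,k}$ is integrable. Under $\Pi$, the norm $\|w_{r,k}\|_2$ tends to $0$ in probability by Lemma \ref{decay}, while its law does not depend on $r$. So $w_{r,k}=0$. The field thus lives on the edge $[e_i,e_j]$. Its $i$-th coordinate solves \eqref{edge} with $s=s_{ij}$, and its initial law $\pi'_{ij}$ is stationary.

Finally, for $\eta\in E_{ij}$, the quantity $n^{-1}\int\rho(\eta(x),\eta(x+n))\,dx$ tends to $1$. It is dominated by its value at $n=1$. So the function $\Gamma$ of $\N_{ij}$ satisfies $\Gamma(n)/n\to\lambda_{ij}$. Since $|\sigma|^2=2s_{ij}^2$ on the edge, \eqref{slope} gives $\pi'_{ij}[\int s_{ij}^2]=1$.

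\emph{Step 3. Nothing else remains.} By subtraction, the restriction of $\N$ to $\{w_0\notin\bigcup E_{ij}\}$ is admissible. Let $\nu'$ and $\Gamma'$ be its marginal and its two-point function. Put
\[
a_k=\int_k^{k+1}\eta(x)\,dx\in K,\qquad F_k=\rho(a_k,a_{k+1}).
\]
Since $\rho$ is affine in each variable and $\Gamma'$ is subadditive, $\nu'[F_0]<\infty$ and $\nu'[\rho(a_0,a_n)]=\Gamma'(n)+O(1)$. For $k\ge0$ and $l\ge1$ define, with $0/0=0$,
\[
R_{k,l}=\frac{\rho(a_{-k},a_l)}{F_{-k}+\dots+F_{l-1}}\in[0,1].
\]
Write $\rho(a_0,a_n)=\sum_{k=0}^{n-1}F_k\,\rho(a_0,a_n)/(F_0+\dots+F_{n-1})$ and shift the $k$-th term by $k$. This gives
\begin{equation}\label{transport}
\frac1n\,\nu'[\rho(a_0,a_n)]=\nu'\Big[F_0\cdot\frac1n\sum_{k=0}^{n-1}R_{k,n-k}\Big].
\end{equation}
We claim that $R_{k,l}\to0$ as $k,l\to\infty$, whenever $F_0>0$ and $\eta\notin\bigcup E_{ij}$. This is clear if $\sum_{k\in\mathbb Z}F_k=\infty$. Otherwise $\sum_kd(a_k)<\infty$, and for $|k|$ large, $a_k$ and $a_{k+1}$ are near the same vertex. So there are $i$ and $j$ with $\int_{-\infty}^0(1-\eta_i)+\int_0^\infty(1-\eta_j)<\infty$. Necessarily $i=j$. Then $\rho(a_{-k},a_l)\to0$, while the denominator is at least $F_0$.

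By dominated convergence in \eqref{transport}, $\Gamma'(n)/n\to0$. Step 1 gives $\nu'[|\sigma(\eta(0))|^2]=0$. By (b), (H2) and continuity, $\nu'$-almost every $\eta$ is a constant vertex. As $\nu'$ is carried by $E^*$, it is zero.
\end{proof}

\subsection{The replacement lemma}
From now on we use Theorem \ref{t1}, which shows that $\pi'_{ij}=\pi_{ij}$. The numbers $\beta_{ij}=[z_iz_j]_{ij}$ are positive and finite. For a solution $u^\gamma$ put
\[
A^\gamma_t=\gamma\int_0^t\!\!\int_\T d(u^\gamma),\qquad \Lambda_{ij}^\gamma(dr,dx)=\gamma\,\beta_{ij}^{-1}\,u^\gamma_{r,i}(x)\,u^\gamma_{r,j}(x)\,dr\,dx .
\]

\begin{corollary}\label{replace}
Let $g$ be continuous with $|g|\le Cd$, let $\varphi\in C(\T)$ and let $t>0$. Then, uniformly over solutions,
\[
I_t:=\gamma\int_0^t\!\!\int_\T\varphi\,g(u^\gamma)-\sum_{i<j}[g]_{ij}\int_{[0,t]\times\T}\varphi\,d\Lambda^\gamma_{ij}\longrightarrow0\quad\text{in }L^2(\Py).
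\]
\end{corollary}

\begin{proof}
By linearity assume $0\le\varphi\le1$. We have $I_t=\gamma\int_0^t\int\varphi\,\tilde g(u^\gamma)$, where $\tilde g=g-\sum_{i<j}[g]_{ij}\beta_{ij}^{-1}z_iz_j$. This function is bounded by $Cd$ and all its front averages vanish. Let $\omega_\gamma$ be the supremum of $|\E I_r|$ over all $r\le t$ and all solutions. By Propositions \ref{limit} and \ref{class}, every sequence of such expectations with $\gamma\to\infty$ has a subsequence that tends to $\sum\lambda_{ij}[\tilde g]_{ij}=0$. Hence $\omega_\gamma\to0$. Restarting at time $r$ gives $|\E[I_t-I_r|\F_r]|\le\omega_\gamma$. Therefore, by \eqref{SD},
\[
\E I_t^2=2\,\E\int_0^t\E[I_t-I_r|\F_r]\,dI_r\le C\,\omega_\gamma\,\E A_t^\gamma\longrightarrow0 .\qedhere
\]
\end{proof}

\subsection{Uniqueness of the limit}
We recall Khasminskii's inequality. If $A$ is continuous, adapted and nondecreasing, and if $\E[A_t-A_r|\F_r]\le\beta$ for all $r\in[t',t]$, then
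\begin{equation}\label{khas}
\E[(A_t-A_{t'})^k\,|\,\F_{t'}]\le k!\,\beta^k,\qquad k\ge1 .
\end{equation}

\begin{lemma}\label{neutraluniq}
On a time interval $[0,T]$, the problem $\mathrm{MP}(0,Q)$ has at most one solution from a given $u_0$.
\end{lemma}

\begin{proof}
Let $\Py^1,\Py^2$ be two solutions. Suppose that the joint laws of $u$ at times $0=t_0<\dots<t_l$ agree, and let $G$ be a bounded function of $u$ at these times. For $t\ge t_l$ and $x\in\T^k$ put
\[
\mu_k(t,x)=(\E^1-\E^2)\big[G\,u_t(x_1)\otimes\dots\otimes u_t(x_k)\big],
\]
and put $\mu_k=0$ for $t<t_l$. We show by induction on $k$ that $\mu_k=0$. This is true for $k=0$.

Let $O\subset\T^k$ be the set of points with distinct coordinates. The martingales $M(\phi)$ attached to test functions with disjoint supports are orthogonal. By It\^o's formula, $\mu_k$ is a distributional solution on $(-\infty,T)\times O$ of
\[
\partial_t\mu_k=\tfrac12\Delta\mu_k+Q_k\mu_k,
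\]
where $Q_k$ is the sum of the actions of $Q^\dagger$ on the $k$ factors. So $\mu_k$ is smooth there, and $Y=|\mu_k|^2$ satisfies $\partial_tY\le\frac12\Delta Y+CY$.

Next we look near the boundary of $O$. If $u_t(x_a)=u_t(x_b)\in K_0$, the tensor product is the image of the product of the $k-1$ factors other than $u_t(x_b)$ by a fixed linear map. By (i) and the induction hypothesis, for almost every $(t,x)$,
\[
Y(t,x)\le C\,(\Py^1+\Py^2)\big(u_t(x_a)\ne u_t(x_b)\big),\qquad a\ne b .
\]
Let $O_\delta$ be the set where two coordinates are at distance at most $2\delta$. By (i) and the continuity of translations in $L^1(\T)$, we get $\int_0^T\int_{O_\delta}Y=o(\delta)$.

Let $\Psi(x)=\prod_{a<b}|\sin\pi(x_a-x_b)|$. On each component of $O$, it is locally a multiple of a Vandermonde determinant of exponentials. It is therefore a positive eigenfunction of $\Delta$, and $\Delta\Psi\le0$. Take a smooth cutoff $\chi_\delta$ that is compactly supported in $O$, equals $1$ outside $O_\delta$, and has derivatives of order $n$ bounded by $C\delta^{-n}$. As $\Psi$ is Lipschitz and $\Psi\le C\delta$ on $O_\delta$, we have $\Delta(\Psi\chi_\delta)\le C\delta^{-1}\one_{O_\delta}$. Testing against $\Psi\chi_\delta$ and letting $\delta\to0$ gives
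\[
\int Y(t)\Psi\le C\int_0^t\!\!\int Y(r)\Psi\,dr .
\]
So $\mu_k=0$. Polynomials in the $\langle u,\phi\rangle$ are dense in $C(\M)$, so the joint laws also agree when one more time is added. By induction on $l$, $\Py^1=\Py^2$.
\end{proof}

\begin{proposition}\label{uniq}
The problem $\mathrm{MP}(c,Q)$ has at most one solution from a given $u_0$.
\end{proposition}

\begin{proof}
Let $\Py^1,\Py^2$ be two solutions, let $\Py=\frac12(\Py^1+\Py^2)$, and fix $T$. For scalar $\varphi$, the quadratic covariation of $\langle u,\varphi e_i\rangle$ and $\langle u,e_j\rangle$ is $-\int\varphi\,d\Lambda_{ij}$. Computing it along suitable partitions, we may take for $\Lambda_{ij}$, and thus for $M(\phi)$, the same functionals of the path under both laws. Write $\Lambda_t=\sum_{i<j}\Lambda_{ij}([0,t]\times\T)$.

Lemma \ref{energy} applies with $\Theta_t=2\Lambda_t$ and $|R|_t\le C(t+\Lambda_t)$. Applied conditionally, it gives $\E^n[\Lambda_{r+h}-\Lambda_r|\F_r]\le C\sqrt h$ for $h$ small and $n=1,2$. By \eqref{khas} on short intervals, $\Lambda_T$ has all exponential moments.

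Consider finite sums $h(r,x)=\sum\xi\,\one_{(t',t]}(r)\,\phi(x)$, with $\xi$ bounded and $\F_{t'}$-measurable. Let $M^h$ be the corresponding elementary integral against $M$, and put
\[
J^h_t=\sum_{i<j}c_{ij}\int_{[0,t]\times\T}(h_i-h_j)\,d\Lambda_{ij}.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
|J^h_t-J^h_r|^2\le C\,(\Lambda_t-\Lambda_r)\,(\langle M^h\rangle_t-\langle M^h\rangle_r).
\end{equation}
So $M_T^h\mapsto\E J_T^h$ is a well defined bounded linear form in $L^2(\Py)$. By Riesz's theorem, there is a continuous martingale $Y$ in the closure of the $M^h$ such that $\E[Y_TM_T^h]=\E J_T^h$ for all $h$. Then $\langle Y,M^h\rangle-J^h$ is a continuous martingale of finite variation, so $\langle Y,M^h\rangle=J^h$. Letting $M^h\to Y$ in \eqref{cs} gives $\langle Y\rangle_T\le C\Lambda_T$. Since $\Py^n\le2\Py$, the process $Y$ is also a martingale under each $\Py^n$, with the same brackets.

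By Novikov's criterion, $Z=\exp(-Y_T-\frac12\langle Y\rangle_T)$ is a probability density for each $\Py^n$. By Girsanov's theorem, both $Z\Py^1$ and $Z\Py^2$ solve $\mathrm{MP}(0,Q)$ on $[0,T]$. They coincide by Lemma \ref{neutraluniq}. As $Z>0$, we get $\Py^1=\Py^2$ on $\F_T$.
\end{proof}

\subsection{End of the proofs}
Let $u^\gamma$ be as in Theorem \ref{t3}. By (H1) and the symmetry of \eqref{avg}, the matrix $c$ in \eqref{cQ} is antisymmetric and $Q$ is a Markov generator.

\emph{Tightness.} By \eqref{SD}, for every bounded stopping time $\tau$ and every $h\le T$,
\[
\E[A^\gamma_{\tau+h}-A^\gamma_\tau\,|\,\F_\tau]\le C(\sqrt h+\gamma^{-1/2}).
\]
By \eqref{khas}, all moments of $A^\gamma_T$ are bounded. The drift and the bracket of $\langle u^\gamma,\phi\rangle$, and the mass of $\Lambda^\gamma_{ij}$, have increments dominated by $C(dt+dA^\gamma)$. By Aldous' criterion, $u^\gamma$ is tight in $C(\R_+,\M)$, jointly with the continuous measure-valued processes $t\mapsto\Lambda^\gamma_{ij}([0,t]\times\cdot)$. Let $(u,\Lambda)$ be a limit point.

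\emph{Condition {\rm(ii)}.} The function $b(z)-Q^\dagger z$ is Lipschitz and vanishes on $K_0$, and $|\sigma_0|^2\le Cd$. So replacing $b(u)$ by $Q^\dagger u$ in the drift, and dropping $\sigma_0$ from the bracket, costs at most $C\eps A_t^\gamma$. By \eqref{cQ} and Theorem \ref{t1},
\[
[f]_{ij}=c_{ij}(e_i-e_j),\qquad [\sigma\sigma^\dagger]_{ij}=(e_i-e_j)(e_i-e_j)^\dagger .
\]
Apply Corollary \ref{replace} to the entries of $f$ and of $\sigma\sigma^\dagger$. It shows that the martingale part of $\langle u^\gamma,\phi\rangle$ and its bracket differ by $o(1)$ in $L^2$ from the expressions in (ii), evaluated at $(u^\gamma,\Lambda^\gamma)$. These expressions are continuous functionals with bounded moments. Hence (ii) holds for $(u,\Lambda)$ in their joint filtration. As in the proof of Proposition \ref{uniq}, $\Lambda$ is a quadratic covariation of $u$, so it is adapted to the completed filtration of $u$.

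\emph{Condition {\rm(i)}.} By scaling and \eqref{nubounds},
\[
\E\int_0^T\!\!\int_\T\rho(u^\gamma_t(x),u^\gamma_t(x+h))\,dx\,dt\le\eps\,\nu_\gamma[\rho(\eta(0),\eta(\gamma h))]+\eps^2\le C(|h|+\eps).
\]
Let $\mathcal A_\delta u(x)$ be the average of $u$ over $[x,x+\delta]$. The properties of $\rho$ give
\begin{equation}\label{strong}
\E\int_0^T\!\!\int_\T\Big(\rho(\mathcal A_\delta u^\gamma,\mathcal A_\delta u^\gamma)+|u^\gamma-\mathcal A_\delta u^\gamma|^2\Big)\le C(\delta+\eps).
\end{equation}
The map $\mathcal A_\delta$ is continuous from $C([0,T],\M)$ to $L^2([0,T]\times\T)$. Letting $\gamma\to\infty$ and then $\delta\to0$ gives $\E\int_0^T\int\rho(u,u)=0$, which is (i).

\emph{Conclusion.} By Proposition \ref{uniq}, $u^\gamma$ converges in law to the unique solution $\overline\Py_{u_0}$. The second term in \eqref{strong} upgrades this to convergence in law in $L^2([0,T]\times\T)$. The convergence holds along every sequence $u^\gamma_0\to u_0$. A diagonal argument then shows that $u_0\mapsto\overline\Py_{u_0}$ is continuous, and the compactness of $\M$ gives the uniform convergence of the semigroups. This proves Theorem \ref{t3}.

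Every pair $(c,Q)$ arises in this way. Take the Wright--Fisher noise, $\sigma_0=0$, $b(z)=Q^\dagger z$ and $f_i(z)=z_i\sum_jc_{ij}z_j$. Then $f_i=c_{ij}s_{ij}^2$ on the edge $[e_i,e_j]$, so $[f_i]_{ij}=c_{ij}$. Hence $\mathrm{MP}(c,Q)$ always has a solution, which is unique and continuous in $u_0$. Conditions (i) and (ii) are preserved by conditioning on $\F_t$ and shifting time, so uniqueness gives the Markov property. This proves Theorem \ref{t2}.\qed

\section{Discussion on the hypotheses}\label{s4}

In \cite{F} the noise is only required to be Lipschitz and to vanish exactly on the vertices. With a dominant reaction this is not enough: the lower bound in (H2) cannot be dropped. Take $q=2$, identify $K$ with $[0,1]$, and consider
\[
\partial_tu=\tfrac12\partial_x^2u+\gamma\,u(1-u)+\sqrt\gamma\,e^{-1/u}(1-u)\,\dot W .
\]
The coefficients are Lipschitz, and all the other hypotheses hold. The solution started from $0$ stays at $0$. We show that the solution started from the constant $a=(\log\gamma)^{-2}$, which tends to $0$, converges to $1$ at every time $t\in(0,1]$. So the semigroups cannot converge uniformly to a Feller semigroup.

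Let $y$ solve $y'=\gamma y(1-y)$ with $y(0)=a$. For large $\gamma$, we have $2a\le y(1/\gamma)\le3a$. On $[0,1/\gamma]$, stop $u$ when $\|u-y\|_\infty$ reaches $a/2$. Until then $u\le4a$, so the noise coefficient is at most $\sqrt\gamma\,e^{-(\log\gamma)^2/4}$. By Gr\"onwall's lemma, $\|u-y\|_\infty$ is at most $e$ times the supremum of the stochastic convolution. The expectation of this supremum is smaller than any power of $1/\gamma$. So, with probability $1-o(1/\gamma)$, we have $u\ge a/2$ on $[0,1/\gamma]\times\T$ and $u_{1/\gamma}\ge a$.

By the Markov property and the comparison theorem, $u\ge a/2$ on $[0,1]\times\T$ with probability $1-o(1)$. Up to the first time this fails, $e^{\gamma at/2}\int(1-u_t)\,dx$ is a supermartingale. Hence $\E\int(1-u_t)\,dx\le e^{-\gamma at/2}+o(1)\to0$, as claimed.

\begin{remark}
For $q=2$, the condition $|f_i|\le Cz_i$ only says that $f$ vanishes on the vertices. For $q\ge3$, it also forbids the reaction to create a third type inside a wall. Without it we expect walls to split, as in \cite{NRS}, and Proposition \ref{uniq} does not cover that case. We have also left open the convergence on the whole line, where the density $Z$ of Proposition \ref{uniq} does not exist. Finally, Theorem \ref{t3} concerns bounded time intervals. For general noise we make no claim about the speed of a front when $t\to\infty$ before $\gamma\to\infty$, which is the order of limits in \cite{MMR}.
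\end{remark}

\section*{Appendix: Proof of the Ergodic Theorem (Theorem \ref{t1})}

\emph{Existence.} Take $q=2$, $b=f=0$, $\sigma_0=0$ and $\sigma_1(z)=-\sigma_2(z)=s(z_1)$. By \eqref{sbounds}, (H1) and (H2) hold, so Subsections \ref{ss1}--\ref{ss3} apply. Start \eqref{spde} from $u_0\equiv(\frac12,\frac12)$. By It\^o's isometry,
\[
\E\int_0^1\|u_t-u_0\|_2^2\,dt\le C\,S(1).
\]
On the other hand $|u-u_0|\ge\frac12-d(u)$, and $\E\int_0^1\int d(u)\to0$ by \eqref{SD}. So $S(1)$ is bounded away from $0$. Apply Proposition \ref{limit} with $\varphi=1$, $t_\gamma=1$ and $g=|\sigma|^2$. The resulting admissible measure is not zero, so $\lambda_{12}>0$ or $\lambda_{21}>0$ in Proposition \ref{class}.

In the first case $\pi=\pi'_{12}$ is stationary for $s$. In the second case, the image $\pi$ of $\pi'_{21}$ by $v\mapsto1-v(-\,\cdot)$ is stationary for $s$. Proposition \ref{class} gives $\pi[\int s^2]=1$. The bound $\nu[d(\eta(0))^{3/4}]<\infty$ gives $\pi[\int(v(1-v))^{3/4}]<\infty$.

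\emph{Coupling.} Let $v_0$ and $v_0'$ be fronts, possibly random. Then $\bar v_0=\max(v_0,v_0')$ is a front too. Approximate $s$ uniformly by Lipschitz functions that vanish at $0$ and $1$. For each of them, solve \eqref{edge} from $v_0$, $v_0'$ and $\bar v_0$ with the same noise. By the comparison theorem, the three solutions stay in $[0,1]$ and the third dominates the other two. The triples are tight. A limit point $(v,v',\bar v)$ consists of three solutions of \eqref{edge} driven by one white noise, with $\bar v\ge\max(v,v')$. By uniqueness in law, $v$ and $v'$ have the required laws. Lemma \ref{decay} applies to $\bar v-v$ and to $\bar v-v'$. Hence $\|v_t-v_t'\|_2\to0$ in probability.

\emph{Convergence and uniqueness.} Take $v_0'$ with law $\pi$. Then $\hat v_t'$ has law $\pi$, and
\[
\mathrm D(\hat v_t,\hat v'_t)\le\|v_t-v'_t\|_2\to0\quad\text{in probability}.
\]
So $\hat v_t$ converges in law to $\pi$ for $\mathrm D$. If the law of $v_0$ is stationary as well, it therefore coincides with $\pi$ on the Borel sets of $\mathrm D$.

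It remains to see that these are the usual Borel sets. Since $\|v-\tau_av'\|_2\to\infty$ as $|a|\to\infty$, the infimum defining $\mathrm D$ is attained. Thus $\mathrm D$ is a separable metric on centred fronts. The centred fronts form a Borel subset of $C(\R,[0,1])$, and each function $\mathrm D(\cdot,v')$ is Borel on it. The identity is then an injective Borel map from a standard Borel space into a separable metric space. By the Lusin--Souslin theorem, the two Borel $\sigma$-fields coincide.\qed

\end{document}
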